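\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{A linking invariant for algebraic surfaces and exotic Galois conjugates}
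\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define an analogue of the linking invariant of plane curves, due to Guerville-Ball\'e and Meilhan, for the canonical curve of a surface of general type. The result is an invariant of the smooth structure, and we use it to show that Galois conjugate surfaces can be homeomorphic without being diffeomorphic. We give two families of examples. The first has finite fundamental groups and arbitrarily many smooth structures in one Galois orbit. The second shows that every automorphism of $\Qb$, other than the identity and complex conjugation, changes the smooth structure of some surface while preserving its topology.
\end{abstract}

\maketitle

\section*{Introduction}

Applying an automorphism $\sigma$ of $\Qb$ to the equations of a projective variety $X$ produces a \emph{conjugate} variety $X^\sigma$. The two have the same Betti numbers, Chern numbers and finite covers, but Serre~\cite{Serre64} discovered that they need not be homeomorphic. Abelson~\cite{Abelson} gave examples with finite fundamental group, Charles~\cite{Charles} examples with different real cohomology algebras, and Schreieder~\cite{Schreieder} simply connected ones. For surfaces, the Galois group acts faithfully on the components of the moduli space (Easton and Vakil~\cite{EV}; see~\cite{LP} for plane curves). The strongest topological result is due to Gonz\'alez-Diez and Jaikin-Zapirain~\cite{GJ}, following Bauer, Catanese and Grunewald~\cite{BCG}: every $\sigma$ other than the identity and complex conjugation changes the fundamental group of some surface.

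A complex surface is a $4$-manifold, and in this dimension the topology is far from determining the smooth structure. This raises the question whether conjugation can produce an exotic smooth structure: \emph{if two conjugate surfaces are homeomorphic, are they diffeomorphic?} The topological results above do not address it, since they distinguish homotopy types. Neither do the classical families of exotic surfaces of general type, such as those of Salvetti~\cite{Salvetti}, which are told apart by the divisibility of the canonical class, a Galois invariant. As far as we know, no pair of conjugate projective surfaces was known to be homeomorphic and not diffeomorphic.

We show that the answer is negative for every automorphism for which it can be. Let $c$ denote complex conjugation, which always preserves the smooth structure. Our main result, Theorem~\ref{thm:main}, is the following. \emph{For every number field $k\subset\Qb$ there is a smooth projective surface $X$ with ample canonical bundle, all of whose conjugates are homeomorphic, and such that $X^\sigma$ and $X^\tau$ can be diffeomorphic only if $\sigma$ agrees on $k$ with $\tau$ or with $c\tau$.} In particular, every $\sigma\neq 1,c$ turns some surface into an exotic copy of itself. We also obtain arbitrarily many exotic conjugates with finite fundamental group (Theorem~\ref{thm:finite}).\\

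Our invariant resembles, and is named after, the linking invariant of Guerville-Ball\'e and Meilhan~\cite{GM}, which generalizes that of~\cite{AFG}. They take the $1$-cycles carried by one plane curve and record their classes in the first homology of the complement of another, modulo an indeterminacy subgroup. These classes form a subgroup, the \emph{global linking}, which the combinatorics does not determine. Artal, Cogolludo and Mart\'in-Morales~\cite{ACM} used this kind of invariant to distinguish conjugate plane curves.

We take a canonical curve of a surface, and record its $1$-cycles in the first homology of a finite cover, with coefficients modulo a prime. The smooth structure knows the canonical curve only up to homology. We remove this indeterminacy by keeping only the cycles cut out on the curve by ambient cohomology classes. By Seiberg--Witten theory, the resulting global linking is a smooth invariant.

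To prescribe it, we start from a surface over $\QQ$ containing a Galois orbit of elliptic curves, and take a triple cover whose branch class involves only some of them. Conjugation changes the chosen curves, and hence the linking. All these curves lie in a region with finite fundamental group. This allows us to build homeomorphisms, even when the group of the whole surface is one for which topological surgery is not known to work.\\

Several ingredients come from earlier work. The base surface is a variant of the Godeaux--Serre construction~\cite{Serre58}. The use of stable classification and cancellation for algebraic surfaces goes back to Hambleton and Kreck~\cite{HK90,HK93}. Metacyclic groups appear in the study of conjugates in~\cite{Abelson}, and dessins d'enfants in~\cite{BCG,GJ}. In our first family, the invariant is twisted by the cyclotomic character, like the Fried--Serre lifting invariant of branched covers.\\

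\noindent\textbf{Convention.} We fix $\Qb\subset\CC$. Topological statements about a variety refer to its complex points. Curves over $\QQ$ need not be geometrically connected. Line bundles are written additively.

\section{The linking invariant}

\subsection{Preliminaries}

We need two known results on $4$-manifolds. The first is the computation of the Seiberg--Witten invariants of minimal surfaces of general type: when $p_g>0$, they are nonzero exactly on the canonical spin$^c$ structure and its conjugate.

\begin{thm}[\cite{Witten}, {\cite[\S7.4]{Morgan}}]\label{thm:SW}
Let $\phi:X\to X'$ be an orientation-preserving diffeomorphism between minimal surfaces of general type with $p_g>0$. Then $\phi^*K_{X'}=\pm K_X$ in $\HH^2(X;\ZZ)$.
\end{thm}

The second is a homeomorphism criterion relative to the boundary.

\begin{thm}[Kreck, Hambleton--Kreck]\label{thm:Kreck}
Let $W$ and $W'$ be compact connected oriented smooth $4$-manifolds with the same boundary, and let $N$ be a finite group. Let $W\cup_\partial -W'\to K(N,1)$ be a map inducing isomorphisms $\pi_1(W)\simeq N\simeq\pi_1(W')$. Assume that:
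\begin{enumerate}
\item the universal covers of $W$ and $W'$ are not spin;
\item $W$ and $W'$ have the same Euler characteristic and signature;
\item the fundamental class of $W\cup_\partial -W'$ maps to zero in $\HH_4(N;\ZZ)$;
\item $W$ is homeomorphic to $W_0\#(S^2\times S^2)\#(S^2\times S^2)$ for some $W_0$.
\end{enumerate}
Then the identity of the boundary extends to an orientation-preserving homeomorphism $W\to W'$.
\end{thm}

This combines two statements. By (1), both manifolds have normal $1$-type $K(N,1)\times BSO$. Its fourth bordism group is $\ZZ\oplus\HH_4(N;\ZZ)$, so by (2), (3) and \cite[Theorem~2]{Kreck} they are stably diffeomorphic relative to the boundary. Since $N$ is finite, (4) allows one to cancel the stabilizations topologically, relative to the boundary; see \cite[Theorem~5]{Kreck}, and also \cite{HK93} and \cite[Theorem~1.1]{CS}.

\subsection{Definition and invariance}

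Let $X$ be a smooth projective surface with fundamental group $\Gamma$, let $p$ be a prime, and let $\Gamma_0$ be a normal subgroup of finite index in $\Gamma$. Denote by $X_0\to X$ the corresponding cover. We identify $\HH_1(X_0;\FF_p)$ with $\HH_1(\Gamma_0;\FF_p)$, on which $\Gamma$ acts by conjugation. For a divisor $D$ on $X$, we write $D_0$ for its pull-back to $X_0$.

\begin{de}
The \emph{linking of $D$ along} $a\in\HH^1(\Gamma_0;\FF_p)$ is
\[
\lk_a(D)=a\cap[D_0]\ \in\ \HH_1(\Gamma_0;\FF_p).
\]
The \emph{global linking} $\L_p(D,\Gamma_0)$ is the subgroup formed by all the classes $\lk_a(D)$.
\end{de}

Thus $\lk_a(D)$ is the class of the $1$-cycle cut out on $D_0$ by a $3$-cycle dual to $a$. It is additive in $D$, and depends only on the homology class of $D$ modulo $p$. Since $[D_0]$ is invariant under deck transformations, the global linking is a $\Gamma$-submodule of $\HH_1(\Gamma_0;\FF_p)$.

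\begin{propo}\label{propo:torus}
Let $C\subset X$ be a smooth curve of genus one such that $\pi_1(C)$ maps into $\Gamma_0$. Let $\alpha,\beta\in\HH_1(\Gamma_0;\FF_p)$ be the images of an oriented basis of $\pi_1(C)$. Then, up to a universal sign,
\[
\lk_a(C)=\sum_{h\in\Gamma/\Gamma_0}\big(a(h\alpha)\,h\beta-a(h\beta)\,h\alpha\big).
\]
\end{propo}

\begin{proof}
The curve $C_0$ is the disjoint union of the translates of one lift of $C$. On a torus with oriented basis $\alpha,\beta$, the cap product of $a$ with the fundamental class is $a(\alpha)\beta-a(\beta)\alpha$.
\end{proof}

\begin{thm}\label{thm:invariance}
Let $X$ and $X'$ be surfaces with ample canonical bundle, $p_g>0$, and the same nonzero signature. Let $\phi:X\to X'$ be a diffeomorphism, and put $\Gamma_0'=\phi_*(\Gamma_0)$. There is a sign such that
\[
\phi_*\big(\lk_{\phi^*a}(K_X)\big)=\pm\lk_a(K_{X'})\quad\text{for all }a\in\HH^1(\Gamma_0';\FF_p).
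\]
In particular, $\phi_*$ maps $\L_p(K_X,\Gamma_0)$ onto $\L_p(K_{X'},\Gamma_0')$.
\end{thm}

\begin{proof}
The assumption on signatures forces $\phi$ to preserve the orientation. By Theorem~\ref{thm:SW}, its lift $X_0\to X_0'$ sends the homology class of $K_{X_0}$ to that of $\pm K_{X_0'}$. The formula follows from the naturality of the cap product.
\end{proof}

\begin{rmk}
Finite coefficients are essential. Over $\QQ$, the hard Lefschetz theorem shows that the global linking of an ample divisor is the whole first homology group.
\end{rmk}

\section{Constructions}

In this section we build surfaces with prescribed linking whose conjugates are all homeomorphic. We start from the following data over $\QQ$:
\begin{itemize}
\item a finite constant group $G$ acting on a smooth projective curve $B$, with kernel $N$ and quotient $B/G=\PP^1$;
\item a point $t_0\in\PP^1(\QQ)$ whose fibre $B_{t_0}$ is a torsor under $G/N$;
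\item a nonempty smooth projective curve $\widetilde\C$ with a free action of $G$, and an equivariant morphism $\widetilde\C\to B_{t_0}$.
\end{itemize}
Put $\C=\widetilde\C/G$. Let $\Gamma$ be the fundamental group of the Borel construction $(EG\times B)/G$. Concretely, fix a component $B_0$ of $B(\CC)$. Then $\Gamma$ consists of the pairs $(g,\tilde g)$, where $g\in G$ preserves $B_0$ and $\tilde g$ lifts $g$ to the universal cover of $B_0$. It contains $N$ as the group of pairs $(g,\mathrm{id})$. For each component $C$ of $\C(\CC)$, the cover $\widetilde\C$ and its map to $B_{t_0}$ define a homomorphism $\pi_1(C)\to N\subset\Gamma$, up to conjugation.

\subsection{The base surface}

\begin{propo}\label{propo:base}
There are a smooth projective surface $S$ over $\QQ$ containing $\C$, a morphism $f:S\to\PP^1$, a closed disc $\DD$ centred at $t_0$, and an isomorphism $\pi_1(S)\simeq\Gamma$, with the following properties.
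\begin{enumerate}
\item The set $U=f^{-1}(\DD)$ is a connected manifold with boundary, and $\pi_1(U)$ maps isomorphically onto $N$.
\item Each fibre over $\DD$ is connected and has a reduced component.
\item The fibre over $t_0$ contains $\C$ and a $(-1)$-curve.
\item For each component $C$ of $\C(\CC)$, the map $\pi_1(C)\to\pi_1(S)$ is the homomorphism defined by $\widetilde\C$.
\end{enumerate}
\end{propo}

\begin{proof}
All general choices below are made over $\QQ$, which is possible because rational points are Zariski dense in affine spaces.

\emph{Step 1: a threefold.} The curve $\widetilde\C$ has a $G$-linearized very ample bundle. Its space of sections is a quotient of a sum of copies of $\QQ[G]$. Hence $\widetilde\C$ embeds equivariantly in $\PP(V)$, where $V$ is a sum of copies of $\QQ[G]$ of dimension $v\geq 8$. Consider
\[
\overline Z=(\PP(V)\times B)/G,
\]
a projective variety of dimension $v$ with a morphism $f$ to $\PP^1$. The curve $\C$ embeds in its fibre over $t_0$. Let $\Sigma\subset\overline Z$ be the image of the pairs whose first coordinate has a nontrivial stabilizer. The eigenspaces in $V$ of an element $g\neq1$ have dimension at most $v/2$, so $\dim\Sigma\leq v/2<v-3$. Moreover $\Sigma$ is disjoint from $\C$, and both $\overline Z$ and its fibre over $t_0$ are smooth outside $\Sigma$.

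Cut $\overline Z$ by $v-3$ general hypersurfaces of large degree containing $\C$. We get a threefold $Z$ which misses $\Sigma$. Let $Y$ be its fibre over $t_0$. By Bertini's theorem, $Z$ and $Y$ are smooth outside $\C$. Along $\C$, the equations of $Y$ give $v-3$ general sections of a globally generated bundle of rank $v-2$, namely a twist of the conormal bundle of $\C$ in the fibre of $\overline Z$. Such sections are dependent only in codimension two, hence nowhere on $\C$. So $Y$ is smooth, and then so is $Z$.

The preimage of $Z$ in $\PP(V)\times B_0$ is a smooth complete intersection of ample divisors. By the Lefschetz theorem it has the same fundamental group as $B_0$. Similarly, the preimage of $Y$ in $\PP(V)\times\{\xi\}$, for $\xi\in B_{t_0}$, is simply connected. As $G$ acts freely over $Z$, we obtain $\pi_1(Z)=\Gamma$ and $\pi_1(Y)=N$, compatibly with the homomorphisms defined by $\widetilde\C$.

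\emph{Step 2: a surface.} Let $M$ be a sufficiently ample bundle on $Z$. Take a general section $s_0$ of $M$ vanishing on $\C$, and a general section $s_1$ of $M-Y$. Then $s_0$ cuts out a reduced curve on $Y$. The section $s_1$ defines a smooth surface, and cuts out on $Y$ a smooth connected curve transverse to the previous one. Let $t$ be the section of $f^*\O(1)$ defining $Y$, and set
\[
S_\varepsilon=\{ts_1+\varepsilon s_0=0\}\subset Z.
\]
The base curve of this pencil is reduced and contains $\C$. At each of its finitely many singular points, one of the divisors $\{s_0=0\}$ and $\{ts_1=0\}$ is smooth. Therefore $S_\varepsilon$ is smooth for all but finitely many $\varepsilon$, and then $\pi_1(S_\varepsilon)=\Gamma$ by the Lefschetz theorem.

Near $Y$, regard $t$ as a coordinate on $\PP^1$ centred at $t_0$. For $\rho>0$ and small $\varepsilon$, put
\[
U_\varepsilon=\{(z,u)\in Z\times\CC\ :\ |u|\leq\rho,\quad t(z)=\varepsilon u,\quad u\,s_1(z)+s_0(z)=0\}.
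\]
For $\varepsilon\neq0$, this is the part of $S_\varepsilon$ lying over the disc $\DD=\{|t|\leq|\varepsilon|\rho\}$. For $\varepsilon=0$, let $\widehat Y$ be the blow-up of $Y$ at the base points of the pencil spanned by $s_0$ and $s_1$. If $\rho$ is large, then $U_0$ is the complement in $\widehat Y$ of a tubular neighbourhood of the smooth fibre $u=\infty$. A meridian of this fibre bounds a disc in an exceptional curve. Hence $\pi_1(U_0)=\pi_1(\widehat Y)=N$.

The family $(U_\varepsilon)$ is proper over the $\varepsilon$-disc. It is submersive along $U_0$, and so is its restriction to the boundary. By Ehresmann's theorem, $U_\varepsilon$ is diffeomorphic to $U_0$ for small $\varepsilon$, compatibly with the maps to $Z$ up to homotopy. Fix a small rational $\varepsilon\neq0$ with $S_\varepsilon$ smooth. Then (1) and (4) hold. The fibres over $\DD$ are ample divisors on fibres of $Z$, hence connected. The curve $\{s_0=s_1=0\}$ is transverse to $Y$ and provides a holomorphic section over $\DD$, which proves (2).

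Finally, let $S$ be the blow-up of $S_\varepsilon$ at a closed point of $\C$, and identify $\C$ with its strict transform. This gives (3) and preserves the other properties.
\end{proof}

\subsection{Triple covers}\label{sec:covers}

Fix an integer $m>1$ prime to $6$, and a nonzero effective divisor $D$ supported on components of $\C(\CC)$. It has finitely many conjugates $\sigma D$, all lying in the interior of $U$. Let $F$ be a smooth fibre of $f$ over an interior point of $\DD$ other than $t_0$. Choose an ample bundle $L_1$ on $S$ defined over $\QQ$, and put
\[
L_0=\tfrac{m-1}{2}K_S+mjL_1,\qquad L_\sigma=L_0+\sigma D.
\]
We take $j$ so large that the following holds for all $\sigma$. The bundles $L_\sigma$, $K_S+2L_\sigma$, $3L_\sigma-F$ and $3L_0-F$ are very ample; the bundle $3L_\sigma$ generates $7$-jets; and $8L_\sigma^2>3\sign(S)$.

Let $X=X(D)$ be the cyclic triple cover $\{y^3=b\}$ of $S$, where $b$ is a section of $3(L_0+D)$ defined over $\Qb$ with smooth zero set. Since $S$ and $L_0$ are defined over $\QQ$, the conjugate $X^\sigma$ is the triple cover of the same surface $S$ given by a section of $3L_\sigma$. Its oriented diffeomorphism type does not depend on this section, because the sections with smooth zero set form a connected space.

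\begin{propo}\label{propo:cover}
The surfaces $X^\sigma$ have ample canonical bundle and $p_g>0$. They have the same Euler characteristic and the same negative signature. The projection to $S$ identifies $\pi_1(X^\sigma)$ with $\Gamma$, and
\[
\lk_a(K_{X^\sigma})=6\lk_a(\sigma D)
\]
for every prime $p$ dividing $m$, every $\Gamma_0$, and every $a\in\HH^1(\Gamma_0;\FF_p)$.
\end{propo}

\begin{proof}
The canonical bundle of $X^\sigma$ is the pull-back of $K_S+2L_\sigma$, so it is ample and has sections. The signature is $3\sign(S)-8L_\sigma^2$. The Euler characteristic depends only on $L_\sigma^2$ and $K_S\cdot L_\sigma$, and these numbers do not depend on $\sigma$. A cyclic cover branched along a smooth ample curve induces an isomorphism of fundamental groups~\cite{Cornalba}.

The canonical class pushes forward to $3(K_S+2L_0)+6\,\sigma D$, and $K_S+2L_0=m(K_S+2jL_1)$. The same holds on the covers associated with $\Gamma_0$, so the last assertion follows from the projection formula.
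\end{proof}

\begin{thm}\label{thm:homeo}
All the conjugates of $X(D)$ are homeomorphic, by orientation-preserving homeomorphisms.
\end{thm}

\begin{proof}
We first show that the conjugates agree over the complement of $U$. Choose a section $b_0$ of $3L_0-F$ whose zero set is smooth and transverse to $\partial U$. Let $s_F$ and $s_\sigma$ be sections defining $F$ and $\sigma D$, and put
\[
b_*=s_F\,b_0\,s_\sigma^3\ \in\ \HH^0(S,3L_\sigma).
\]
The sections $s_F$ and $s_\sigma$ do not vanish on $S\setminus\Int U$. Over this set, dividing $y$ by $s_\sigma$ identifies $\{y^3=b_*\}$ with the manifold $X_{\mathrm{out}}=\{y^3=s_Fb_0\}$, which is independent of $\sigma$.

Let $\O_\sigma$ be a small ball around $b_*$ in $\HH^0(S,3L_\sigma)$. By Ehresmann's theorem, the covers of $S\setminus\Int U$ defined by all $b\in\O_\sigma$ are identified with $X_{\mathrm{out}}$, compatibly with the projections up to a homotopy preserving the boundaries. Taking $b\in\O_\sigma$ with smooth zero set, we get
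\[
X^\sigma\simeq X_{\mathrm{out}}\cup_\partial W_\sigma,
\]
where $W_\sigma$ is a triple cover of $U$. These sections $b$ form a connected dense subset of $\O_\sigma$. So we may use different ones to establish the three following properties of $W_\sigma$.

\emph{(a) The map $\pi_1(W_\sigma)\to\pi_1(U)=N$ is an isomorphism.} Take a general section $b_1$ of $3L_\sigma-F$ close to $b_0s_\sigma^3$. Its zero set $\Theta_1$ is smooth, irreducible and transverse to $F$, and contains no component of a fibre. Consider $\Pi=\pi_1(U\setminus(\Theta_1\cup F))$.

Outside finitely many values, $f$ makes $U\setminus\Theta_1$ a fibre bundle with connected fibre $F^\circ=F\setminus\Theta_1$. By Proposition~\ref{propo:base}(2), a small loop around an exceptional value lifts to the boundary of a disc which is transverse to a reduced component and misses $\Theta_1\cup F$. Hence $\Pi$ is generated by the image of $\pi_1(F^\circ)$ and by a meridian $\mu$ of $F$. The bundle is trivial near $F$, so $\mu$ is central in $\Pi$.

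Now let $b$ be a general small perturbation of $s_Fb_1$. Its zero set $\Theta$ is obtained by smoothing the nodes of $\Theta_1\cup F$. Up to homotopy, each smoothing attaches a $2$-cell to the complement, so $\pi_1(U\setminus\Theta)$ is a quotient of $\Pi$. Every component of $\Theta_1\cap U$ maps onto $\DD$ and therefore meets $F$. It follows that $\Theta\cap U$ is connected, and that the kernel of $\pi_1(U\setminus\Theta)\to\pi_1(U)$ is generated by the central element $\mu$. The triple cover is given by a homomorphism $\psi:\pi_1(U\setminus\Theta)\to\ZZ/3$ with $\psi(\mu)\neq0$. Consequently
\[
\pi_1(W_\sigma)=\ker\psi/\langle\mu^3\rangle\simeq\pi_1(U\setminus\Theta)/\langle\mu\rangle=\pi_1(U).
\]

\emph{(b) The universal cover of $W_\sigma$ is not spin.} By (a), it is a branched triple cover of the universal cover of $U$. The latter contains a lift of a $(-1)$-curve. The pull-back of its class has self-intersection $-3$, which is odd.

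\emph{(c) The manifold $W_\sigma$ splits off two copies of $S^2\times S^2$ topologically.} At a point of $\sigma D$, choose coordinates $(u,w)$ in which the support of $\sigma D$ is $\{u=0\}$. Then $u^3$ divides $b_*$. Let $b_2$ be a section of $3L_\sigma$ with $7$-jet $u^2+w^7$. For small $\eta\neq0$, the section $b_*+\eta b_2$ lies in $\O_\sigma$ and has a singularity of type $u^2+w^7$ at this point. Perturbing it, we see that $W_\sigma$ contains the Milnor fibre of $y^3=u^2+w^7$. This Milnor fibre is simply connected, its boundary is a homology sphere, and its intersection form is the sum of $-E_8$ and two hyperbolic planes. By the classification of simply connected $4$-manifolds with boundary a given homology sphere~\cite{Freedman,Boyer}, it splits off two copies of $S^2\times S^2$.

We can now compare $W_\sigma$ and $W_\tau$. They have the same Euler characteristic and signature, by Proposition~\ref{propo:cover} and additivity. Their projections to $U$ agree on the boundary up to homotopy, so they define a map
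\[
W_\sigma\cup_\partial -W_\tau\longrightarrow U\longrightarrow K(N,1).
\]
It kills the fundamental class, since $\HH_4(U;\ZZ)=0$. Together with (a), (b) and (c), these are the hypotheses of Theorem~\ref{thm:Kreck}. We obtain a homeomorphism $W_\sigma\to W_\tau$ which is the identity on the boundary, and we extend it by the identity of $X_{\mathrm{out}}$.
\end{proof}

\section{Applications}

Both applications use the following curves. Let $E$ be an elliptic curve over $\Qb$, and identify $A=(\ZZ/m)^2$ with its group of $m$-torsion points, acting by translations. Suppose that $A$ is a subgroup of $N$, and choose $\xi\in B_{t_0}(\Qb)$. The induced curve $G\times_AE$ has a free action of $G$, and maps equivariantly to $B_{t_0}$ by $[g,e]\mapsto g\xi$. These objects are defined over some number field, and we regard them as schemes over $\QQ$. This gives an admissible curve $\widetilde\C$.

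The components of $\C(\CC)$ are then the conjugates $\sigma C=E^\sigma/A$ of $C=E/A$. The component $E^\sigma$ over $\sigma C$ maps to the point $\sigma\xi$ of $B$.

\subsection{Finite fundamental groups}

Let $p\geq5$ be a prime. Choose distinct primes $\ell_1,\ell_2$ congruent to $1$ modulo $p$, and set
\[
G=(\ZZ/\ell_1\rtimes\ZZ/p)\times(\ZZ/\ell_2\rtimes\ZZ/p),
\]
where both factors are nonabelian. Let $G$ act trivially on $B=\PP^1$, so that $\Gamma=N=G$. Take $m=p$, and let $A$ be the product of the two subgroups $\ZZ/p$, with its standard basis $x,y$. With $C$ as above, put $X=X(C)$. We write $\chi$ for the cyclotomic character modulo $p$.

\begin{thm}\label{thm:finite}
The conjugates of $X$ are all homeomorphic, with fundamental group $G$. If $X^\sigma$ and $X^\tau$ are diffeomorphic, then $\chi(\sigma)=\pm\chi(\tau)$. Hence the conjugates of $X$ realize at least $(p-1)/2$ smooth structures on one topological $4$-manifold.
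\end{thm}

\begin{proof}
The first assertion follows from Proposition~\ref{propo:cover} and Theorem~\ref{thm:homeo}.

The group $A$ maps isomorphically onto the abelianization of $G$. The two characters $G\to\operatorname{Aut}(\ZZ/\ell_i)$ given by conjugation are preserved by every automorphism of $G$, and together they are injective on the abelianization. So every automorphism of $G$ fixes the basis $a_1,a_2$ of $\HH^1(G;\FF_p)$ dual to $x,y$. By Theorem~\ref{thm:invariance} with $\Gamma_0=G$, the element
\[
\lambda_\sigma=a_2\big(\lk_{a_1}(K_{X^\sigma})\big)=6\,a_2\big(\lk_{a_1}(\sigma C)\big)\in\FF_p
\]
is, up to sign, a diffeomorphism invariant of $X^\sigma$.

Write $E^\sigma=\CC/\Lambda$, so that $\pi_1(\sigma C)=\frac1p\Lambda$. Let $\alpha,\beta\in A$ be the images of an oriented basis of this lattice, and define $\kappa_\sigma\in\FF_p^*$ by $x\wedge y=\kappa_\sigma\,\alpha\wedge\beta$. Proposition~\ref{propo:torus} gives $\lambda_\sigma=\pm6/\kappa_\sigma$. On the other hand, the Weil pairing of $\alpha$ and $\beta$ on $E^\sigma$ is $\exp(\pm2\pi i/p)$, with a universal sign. That of $x$ and $y$ is therefore $\exp(\pm2\pi i\kappa_\sigma/p)$. The Weil pairing commutes with Galois conjugation, so $\kappa_\sigma=\chi(\sigma)\kappa_{\mathrm{id}}$, and the result follows.
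\end{proof}

\subsection{The absolute Galois group}

A \emph{regular dessin} is a connected Galois cover of $\PP^1$ over $\Qb$, unramified outside $\{0,1,\infty\}$. By~\cite{GJ}, the group $\Gal(\Qb/\QQ)$ acts faithfully on the isomorphism classes of regular dessins. The stabilizers are open subgroups. Given a number field $k\subset\Qb$, compactness thus provides regular dessins $T_1,\dots,T_r$, with $r\geq1$, such that
\begin{equation}\label{eq:dessins}
\sigma T_i\simeq T_i\ \text{ for all }i\quad\Longrightarrow\quad\sigma|_k=\mathrm{id}.
\end{equation}

Choose a model of each $T_i$ over a number field, and regard it as a scheme over $\QQ$. Choose distinct primes $q_1,q_2\geq5$ larger than the degrees of the $T_i$. Let $T\to\PP^1$ be the disjoint union of these schemes and of the two covers $z\mapsto z^{q_1}$ and $z\mapsto1-z^{q_2}$. It is defined over $\QQ$, and every conjugate $\sigma T_i$ is a component of $T(\CC)$. Let $n$ be its degree, and let $\Omega$ be its fibre over $t_0=2$.

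Let $e_0,e_1,e_\infty$ be the orders of the local monodromies of $T$. The prime $q_1$ divides exactly $e_0$ and $e_\infty$, and $q_2$ divides exactly $e_1$ and $e_\infty$. So these orders are distinct and at least $5$. The orbifold fundamental group $\Delta$ of $\PP^1$ with these three cone points is a hyperbolic triangle group. It acts on $\Omega$, with kernel $\Delta_0$ and image $H$.

For a component $T'$ of $T(\CC)$, let $R(T')\subset\Delta$ be the kernel of the action on $\Omega\cap T'$. If $T'$ is a regular dessin, then $R(T')$ determines it up to isomorphism. Complex conjugation on $\PP^1$ induces an automorphism $\iota$ of $\Delta$, and $\iota(R(T'))=R(cT')$. Every automorphism of $\Delta$ is induced by a homeomorphism of the orbifold~\cite{Macbeath}, which fixes the three cone points because their orders are distinct. Hence every automorphism of $\Delta$ is inner, or is the composite of $\iota$ with an inner one.

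Choose distinct primes $p_1,\dots,p_r>n$, and put
\[
m=p_1\cdots p_r,\qquad A=(\ZZ/m)^2,\qquad G=A^n\rtimes\mathfrak S_n.
\]
Consider the \'etale cover of $\PP^1\setminus\{0,1,\infty\}$ whose fibre over $t$ is the set of bijections from $\{1,\dots,n\}$ to the fibre of $T$ over $t$. Let $B$ be its smooth projective model, which is defined over $\QQ$. The group $G$ acts on $B$ through $\mathfrak S_n$, by $g\xi=\xi\circ g^{-1}$, with kernel $N=A^n$. A base point $\xi_0\in B_{t_0}$ identifies $\{1,\dots,n\}$ with $\Omega$, and gives
\[
N=\bigoplus_{\omega\in\Omega}A_\omega,\qquad\Gamma=N\rtimes\Delta,
\]
where $\Delta$ permutes the copies $A_\omega$ of $A$. Let $\Gamma_0=N\times\Delta_0$. This is the centralizer of $N$ in $\Gamma$, and $\Gamma/\Gamma_0=H$.

For each $i$, choose $\xi_i\in B_{t_0}(\Qb)$ such that $\omega_i=\xi_i(1)$ lies in $T_i$. Apply the construction at the beginning of this section to $\xi_i$ and to the first factor $A$ of $A^n$. Let $\widetilde\C$ be the disjoint union of the $r$ curves so obtained, and let $C_i\subset\C(\CC)$ be the copy of $E/A$ attached to $\xi_i$. Finally, set
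\[
D=\sum_{i=1}^r\frac m{p_i}\,C_i,\qquad X=X(D).
\]

\begin{lem}\label{lem:linking}
For all $\sigma$ and $i$, we have
\[
\L_{p_i}(K_{X^\sigma},\Gamma_0)=\bigoplus_{\omega\in\Omega\cap\sigma T_i}A_\omega\otimes\FF_{p_i}\ \subset\ \HH_1(\Gamma_0;\FF_{p_i}).
\]
In particular, the kernel of the action of $\Gamma$ on this global linking is $N\rtimes R(\sigma T_i)$.
\end{lem}

\begin{proof}
Write $p=p_i$. Modulo $p$, the divisor $6\,\sigma D$ is a nonzero multiple of $\sigma C_i$. By Proposition~\ref{propo:cover}, it suffices to compute $\L_p(\sigma C_i,\Gamma_0)$.

Write $\sigma\xi_i=g\xi_0$ with $g\in\mathfrak S_n$. The translate by $g^{-1}$ of the component $E^\sigma$ lies over $\xi_0$. Its stabilizer is the factor of $A^n$ of index $g^{-1}(1)$, and $\xi_0(g^{-1}(1))=\sigma\omega_i$. Hence $\pi_1(\sigma C_i)$ maps onto $A_{\sigma\omega_i}$, and an oriented basis maps to a basis $\alpha,\beta$ of $A$. Denote by $\alpha_\omega,\beta_\omega$ the corresponding basis of $A_\omega\otimes\FF_p$.

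The $H$-orbit of $\sigma\omega_i$ is $\Omega\cap\sigma T_i$. If $d$ is the order of its stabilizer, Proposition~\ref{propo:torus} gives
\[
\lk_a(\sigma C_i)=\pm d\sum_{\omega\in\Omega\cap\sigma T_i}\big(a(\alpha_\omega)\beta_\omega-a(\beta_\omega)\alpha_\omega\big).
\]
The integer $d$ is prime to $p$, because $p>n$. Since $\Gamma_0=N\times\Delta_0$, the values $a(\alpha_\omega)$ and $a(\beta_\omega)$ can be prescribed arbitrarily. This proves the formula. The group $N$ acts trivially on the resulting module, and $\Delta$ acts by permuting its summands, whence the last assertion.
\end{proof}

\begin{thm}\label{thm:main}
The surface $X$ is smooth and projective, with ample canonical bundle, and all its conjugates are homeomorphic. If $X^\sigma$ and $X^\tau$ are diffeomorphic, then $\sigma|_k=\tau|_k$ or $\sigma|_k=c\tau|_k$.
\end{thm}

\begin{proof}
The first sentence follows from Proposition~\ref{propo:cover} and Theorem~\ref{thm:homeo}.

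A diffeomorphism $X^\tau\to X^\sigma$ induces an automorphism $\phi$ of $\Gamma$. As $\Delta$ has no nontrivial finite normal subgroup, $N$ is the largest finite normal subgroup of $\Gamma$. So $\phi$ preserves $N$ and its centralizer $\Gamma_0$, and induces an automorphism $\bar\phi$ of $\Delta$.

By Theorem~\ref{thm:invariance}, $\phi$ maps $\L_{p_i}(K_{X^\tau},\Gamma_0)$ onto $\L_{p_i}(K_{X^\sigma},\Gamma_0)$ for every $i$. It therefore matches the kernels of the actions of $\Gamma$ on these modules. By Lemma~\ref{lem:linking},
\[
\bar\phi\big(R(\tau T_i)\big)=R(\sigma T_i)\quad\text{for all }i.
\]
If $\bar\phi$ is inner, then $\sigma T_i\simeq\tau T_i$ for all $i$, since these subgroups are normal. Otherwise $\bar\phi$ differs from $\iota$ by an inner automorphism, and $\sigma T_i\simeq c\tau T_i$ for all $i$. We conclude by applying~\eqref{eq:dessins} to $\tau^{-1}\sigma$ or to $(c\tau)^{-1}\sigma$.
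\end{proof}

\begin{cor}
Let $\sigma\in\Gal(\Qb/\QQ)$ be different from the identity and from complex conjugation. There is a smooth projective surface $X$ over $\Qb$, with ample canonical bundle, such that $X^\sigma$ is homeomorphic but not diffeomorphic to $X$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to a number field on which $\sigma$ differs both from the identity and from $c$.
\end{proof}

\begin{rmk}
The two exceptions are necessary, since complex conjugation of coordinates is a diffeomorphism from $X$ to $X^c$. The linking invariant vanishes on simply connected surfaces, and we do not know whether these can have exotic conjugates.
\end{rmk}

\end{document}
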